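\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Theorem}

\renewcommand{\O}{\mathcal{O}}
\newcommand{\shA}{\mathcal{A}}
\newcommand{\shB}{\mathcal{B}}
\newcommand{\shE}{\mathcal{E}}
\newcommand{\shF}{\mathcal{F}}
\newcommand{\shG}{\mathcal{G}}
\newcommand{\shH}{\mathcal{H}}
\newcommand{\shI}{\mathcal{I}}
\newcommand{\shJ}{\mathcal{J}}
\newcommand{\shL}{\mathcal{L}}
\newcommand{\shM}{\mathcal{M}}
\newcommand{\shN}{\mathcal{N}}
\newcommand{\shV}{\mathcal{V}}
\newcommand{\shExt}{\mathcal{E}\!\mathit{xt}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
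\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title[Global resolutions for normal threefolds]
{Existence of global resolutions for normal threefolds over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that on a separated normal threefold over a finite field, or over an algebraic extension of a finite field, every coherent sheaf is a quotient of a vector bundle. The singularities are arbitrary, and the Picard group may vanish. The proof produces a locally complete intersection curve that replaces the missing ample divisor. It follows that vector bundles and perfect complexes on such threefolds have the same $K$-theory. Examples show that the theorem extends neither to normal fourfolds nor to reduced threefolds.
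\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $Y$ be a separated scheme of finite type over a field. Is every coherent $\O_Y$-module a quotient of a vector bundle? If so, $Y$ is said to have the \emph{resolution property}. The question was put forward, for schemes and stacks, by Totaro \cite{Totaro}. A positive answer for $Y$ allows one to compute its $K$-theory with vector bundles, and to write $Y$ as the quotient of a quasiaffine scheme by a general linear group.

The resolution property is classical in the presence of an ample family of invertible sheaves (\cite{SGA6}, Expos\'e II). A normal variety, however, need not carry any nontrivial invertible sheaf. Schr\"oer and Vezzosi proved the resolution property for all separated normal surfaces (\cite{SV}, Theorem 2.1). Gross \cite{Gross} removed the normality assumption, and Mathur \cite{Mathur} treated normal algebraic spaces of dimension two. In higher dimensions, Mathur and Schr\"oer \cite{MS} showed that a reduced separated excellent scheme acquires the resolution property once a suitable closed set of codimension at least three is deleted. For a threefold this leaves out finitely many points, and they single out the case of threefolds as open. Even on proper toric threefolds it takes some effort to find one nontrivial vector bundle, see Payne \cite{Payne} and Perling and Schr\"oer \cite{PS}.

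Our main result (Theorem \ref{main}) carries the theorem of Schr\"oer and Vezzosi one dimension further when the ground field is algebraic over a finite field. Together with Proposition \ref{fourfold}, it determines the dimensions in which their statement holds over such fields.

\begin{maintheorem}
Let $k$ be an algebraic extension of a finite field. Every separated normal $k$-scheme of finite type and dimension at most three has the resolution property. In each dimension $n\geq 4$ there is one that does not.
\end{maintheorem}

Normality cannot be dropped either (Proposition \ref{nonnormal}), in contrast to the case of surfaces.

The proof has two main parts. Theorem \ref{criterion}, valid over any field, constructs vector bundles from a \emph{positive curve}. This is a locally complete intersection curve with positive normal bundle whose complement has cohomological dimension at most one. Theorem \ref{curves} shows that every proper normal threefold over $\overline{\FF}_p$ contains such a curve. The curve may meet the singular locus, and the difficulty is to cut it out by two equations there. On the complement of the curve we use the gluing method of \cite{MS}.

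The ground field enters through three facts about $\overline{\FF}_p$: normal proper surfaces are projective, nef and big divisors on surfaces are semiample, and numerically trivial invertible sheaves on curves have finite order. We make no claim about normal threefolds over other fields, and we do not bound the ranks of our vector bundles.

\section{Existence of vector bundles}

In this section, $Y$ is a proper scheme over an arbitrary field. Vector bundles have finite rank, and $K_0$ denotes the Grothendieck group of perfect complexes. The \emph{amplitude} of a perfect complex is its Tor-amplitude, in cohomological indexing.

Let $C\subset Y$ be a closed subscheme whose irreducible components are one-dimensional. Write $\shI$ for its ideal and $U=Y-C$ for its complement. We call $C$ a \emph{positive curve} if the following hold:
\begin{enumerate}
\item[(P1)] At each point of $C$, the ideal $\shI$ is generated by a regular sequence of length two.
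\item[(P2)] On the normalization of each irreducible component of $C$, the pullback of the normal bundle $\shN=(\shI/\shI^2)^\vee$ is an extension of two invertible sheaves of positive degree.
\item[(P3)] We have $H^i(U,\shF)=0$ for all $i\geq 2$ and all quasicoherent $\shF$.
\end{enumerate}
This definition is modelled on Ottem's characterization of ample subschemes (\cite{Ottem}, Theorem 5.4).

\begin{theorem}
\label{criterion}
Let $C\subset Y$ be a positive curve and $\shM$ a coherent $\O_Y$-module. Suppose that $\shM|_U$ is a quotient of a vector bundle whose class lies in the image of $K_0(Y)\ra K_0(U)$. Then $\shM$ is a quotient of a vector bundle on $Y$.
\end{theorem}

The plan is to extend the given bundle to a perfect complex on $Y$, and then to remove the unwanted cohomology sheaves by forming cones. This resembles the shortening of complexes in the work of Roberts and Srinivas \cite{RS}. Here the powers $\shI^m$ serve as antiample sheaves.

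By (P1), the sheaf $\shG_m=\shI^m/\shI^{m+1}=\Sym^m(\shN^\vee)$ is locally free on $C$. We write $\shG_m^*$ for its dual on $C$. Locally there is an exact sequence
\begin{equation}
\label{powers}
0\lra\O_Y^{\oplus m}\lra\O_Y^{\oplus m+1}\lra\shI^m\lra 0.
\end{equation}
So $\shI^m$ is perfect, and each quotient $\shI^m/\shI^{m'}$ is perfect of amplitude $[-2,0]$. We shall also use the formula
\begin{equation}
\label{deligne}
\varinjlim\nolimits_m\Ext^i(\shI^m,Q)=H^i(U,Q),
\end{equation}
valid for bounded complexes $Q$ with coherent cohomology (\cite{SGA2}, Expos\'e II).

\begin{proposition}
\label{vanishing}
\textup{(i)} For each coherent $\O_C$-module $\shF$ and all $m\gg0$, the sheaf $\shG_m^*\otimes\shF$ is globally generated and has vanishing $H^1$.

\textup{(ii)} For each coherent $\O_Y$-module $\shF$ and all $m\gg0$, we have $\Ext^i(\shI^m,\shF)=0$ for all $i\geq2$.
\end{proposition}

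\begin{proof}
(i) To prove the vanishing, we may assume by d\'evissage that $\shF$ lives on an integral component of $C$. Let $\nu$ be its normalization. There is a map to $\shF$, with cokernel of finite length, from a finite sum of sheaves $\nu_*\shL$ with $\shL$ invertible. As $H^1$ is right exact on a curve, it suffices to treat $\shF=\nu_*\shL$. By (P2), the bundle $\nu^*\shG_m^*$ has a filtration with invertible quotients of degree at least $m$, and the vanishing follows. Applying it to the twist of $\shF$ by the inverse of a very ample sheaf, we see that $\shG_m^*\otimes\shF$ is $0$-regular for $m\gg0$, hence globally generated.

(ii) We follow the stabilization argument in \cite{Ottem}. The sheaves
$$
\shExt^q(\shG_m,\shF)=\shG_m^*\otimes\shExt^q(\O_C,\shF)
$$
vanish for $q>2$, and have no higher cohomology for $m\gg0$ by (i). So $\Ext^j(\shG_m,\shF)=0$ for $j\geq3$. Hence the maps $\Ext^i(\shI^m,\shF)\ra\Ext^i(\shI^{m+1},\shF)$ are surjective for $i\geq2$ and $m\gg0$. These vector spaces are finite-dimensional, and their direct limit is zero by (\ref{deligne}) and (P3). Thus they are eventually zero. By (\ref{powers}), only the finitely many degrees $i\leq\dim Y+1$ matter.
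\end{proof}

Serre's construction now gives the first vector bundles.

\begin{proposition}
\label{serre}
For $m\gg0$, the ideal $\shI^m$ is a quotient of a vector bundle.
\end{proposition}

\begin{proof}
The sequence $0\ra\shI^m\ra\shI^{m-1}\ra\shG_{m-1}\ra0$ yields a surjection
$$
\shExt^1(\shI^m,\O_Y)\lra\shExt^2(\shG_{m-1},\O_Y)=\shG_{m-1}^*\otimes\det\shN.
$$
The source is supported on $C$ and locally generated by $m$ elements, by (\ref{powers}). The target is locally free of rank $m$ on $C$. So the map is bijective on all fibers.

For $m\gg0$ the target is globally generated. Moreover, the map
$$
\Ext^1(\shI^m,\O_Y)\lra\Ext^2(\shG_{m-1},\O_Y)=H^0(C,\shG_{m-1}^*\otimes\det\shN)
$$
is surjective, because $\Ext^2(\shI^{m-1},\O_Y)=0$. By Nakayama's Lemma, a basis of $\Ext^1(\shI^m,\O_Y)$ generates the sheaf $\shExt^1(\shI^m,\O_Y)$. The corresponding extension $0\ra\O_Y^{\oplus n}\ra\shV\ra\shI^m\ra0$ has $\shExt^1(\shV,\O_Y)=0$. The stalks of $\shV$ have projective dimension at most one, so they are free.
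\end{proof}

\begin{proposition}
\label{cones}
Let $Q$ be a bounded complex on $Y$ with coherent cohomology such that $Q|_U$ is concentrated in degree zero.

\textup{(i)} There is an exact triangle $Q\ra Q'\ra L\ra Q[1]$ such that $\shH^a(Q')=0$ for $a\geq2$, the complex $L$ is perfect, and $L|_U=0$.

\textup{(ii)} There is an exact triangle $Q\ra Q'\ra L\ra Q[1]$ such that $\shH^a(Q')=0$ for $a\geq1$, the complex $L$ is perfect with amplitude in $[-1,\infty)$, and $L|_U$ is a vector bundle. If $\shH^a(Q)=0$ for $a\geq2$, we may take $L$ to be a vector bundle.
\end{proposition}

\begin{proof}
Suppose that the highest nonzero cohomology sheaf $\shE=\shH^a(Q)$ has degree $a\geq1$. It is annihilated by some power $\shI^e$. Let $\shE_0\subset\shE$ be the subsheaf annihilated by $\shI$, so that $\shI^{e-1}$ annihilates $\shE/\shE_0$. For $m\gg0$, Proposition \ref{vanishing}(i) gives surjections $(\shI^m)^{\oplus n}\ra\shG_m^{\oplus n}\ra\shE_0$. The obstructions to lifting the composite to a morphism
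$$
u:(\shI^m)^{\oplus n}\lra Q[a]
$$
lie in the groups $\Ext^{a+1-j}(\shI^m,\shH^j(Q))^{\oplus n}$ with $j<a$. These vanish for $m\gg0$, so $u$ exists.

If $a\geq2$, then $H^a(U,Q)=0$ by (P3). By (\ref{deligne}), the morphism $u$ factors over $\shF=(\shI^m/\shI^{m'})^{\oplus n}$ for some $m'\geq m$. If $a=1$, we compose $u$ with a surjection from a vector bundle $\shF$, using Proposition \ref{serre}. In both cases we get a morphism $\shF[-a]\ra Q$ whose image in $\shE$ is $\shE_0$. Its cone satisfies the hypothesis on $Q$. It has cohomology $\shE/\shE_0$ in degree $a$ and none above.

Repeating this finitely often, we remove the cohomology in degrees $\geq2$, and then, for (ii), in degree one. The complex $L$ is an iterated extension of the complexes $\shF[1-a]$ that occur. For $a\geq2$ these vanish on $U$ and have amplitude $[a-3,a-1]$. For $a=1$ they are vector bundles.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
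By \cite{TT}, Key Proposition 5.2.2, a perfect complex on $U$ extends to $Y$ if its class in $K_0$ does. So the given vector bundle is the restriction of a perfect complex $P$. By (\ref{deligne}), the given surjection extends to a morphism $P\ra\shM$ after we replace $P$ by some $\shI^m\otimes^LP$. We now modify $P$ three times. Throughout, $P|_U$ remains a vector bundle that surjects onto $\shM|_U$.

First, apply Proposition \ref{cones}(i) to $Q=P^\vee$. The dual morphism $Q'^\vee\ra P$ is an isomorphism on $U$. Replacing $P$ by $Q'^\vee$, we may assume that $P$ has amplitude in $[-1,\infty)$.

Second, complete our morphism to a triangle $Q\ra P\ra\shM\ra Q[1]$. Then $Q|_U$ is concentrated in degree zero, and we apply Proposition \ref{cones}(ii). Let $P'$ be the cone of the composite $L[-1]\ra Q\ra P$. The octahedral axiom gives exact triangles
$$
P\lra P'\lra L\lra P[1]\quad\text{and}\quad Q'\lra P'\lra\shM\lra Q'[1].
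$$
By the first, $P'$ is perfect with amplitude in $[-1,\infty)$ and is a vector bundle on $U$. By the second, $P'$ has no cohomology in positive degrees and $\shH^0(P')\ra\shM$ is surjective. So we may assume that $P$ has amplitude $[-1,0]$ and that $\shH^0(P)$ surjects onto $\shM$.

Third, apply Proposition \ref{cones}(ii) to $Q=P^\vee$, which has amplitude $[0,1]$. Now $L$ is a vector bundle. So $Q'$ has amplitude $[0,1]$ and $\shH^1(Q')=0$, which means that $Q'$ is a vector bundle. The dual triangle $L^\vee\ra Q'^\vee\ra P\ra L^\vee[1]$ shows that $Q'^\vee$ surjects onto $\shH^0(P)$, hence onto $\shM$.
\end{proof}

\section{Existence of positive curves}

In this section the ground field is $k=\overline{\FF}_p$, and $Y$ is an integral normal proper threefold. We call a separated noetherian scheme \emph{two-step affine} if it contains an affine open subset whose reduced complement is affine.

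\begin{theorem}
\label{curves}
There is a positive curve $C\subset Y$ whose complement is contained in a two-step affine open subset of $Y$.
\end{theorem}

The curve will come from a projective resolution $X$ of $Y$. We first choose a curve $\Gamma$ on a thickening of the exceptional divisor that imitates the strict transform of a Cartier divisor on $Y$. A general surface $D\subset X$ of large degree through $\Gamma$ meets the exceptional divisor in $\Gamma$ and a residual curve, and the residual curve turns out to be contractible on $D$. Hence there are many curves on $D$ that meet the exceptional divisor only on $\Gamma$. A suitable one becomes a locally complete intersection in $Y$. As in \cite{SV}, what happens on $Y$ is controlled by a fixed infinitesimal neighborhood of the exceptional locus.

By Chow's Lemma and resolution of singularities for threefolds \cite{CP}, there is a birational morphism $f:X\ra Y$ with $X$ smooth and projective. As $Y$ is normal, $f$ is an isomorphism outside a nonempty reduced closed subscheme $Z\subset Y$ of dimension at most one. After blowing up $f^{-1}(Z)$ and resolving again, we may assume that $E=f^{-1}(Z)$ is a union of prime divisors $E_1,\ldots,E_n$. We number them so that $f(E_j)$ is a curve for $j\leq r$ and a point for $j>r$. The case $r=0$ is allowed. The index $i$ will run through $1,\ldots,r$. Fix a very ample divisor $H$ on $X$.

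Recall that if a negative definite symmetric matrix has nonnegative entries off the diagonal, then the negative of its inverse preserves vectors with positive entries.

\begin{proposition}
\label{numbers}
There are rational numbers $b_1,\ldots,b_n>0$ such that
$$
\lambda_j=\Big(H+\sum\nolimits_l b_lE_l\Big)\cdot E_j\cdot H
$$
is positive for $j\leq r$ and zero for $j>r$.
\end{proposition}

\begin{proof}
The matrix $(E_j\cdot E_l\cdot H)_{j,l>r}$ is negative definite, because $f$ contracts the corresponding curves on a general member of $|H|$. Put $b_1=\ldots=b_r=\varepsilon$ and solve the equations $\lambda_j=0$, $j>r$, for the remaining coefficients. For $\varepsilon=0$ these coefficients are positive, and $\lambda_i\geq H^2\cdot E_i>0$. Both positivity properties persist for small rational $\varepsilon>0$.
\end{proof}

Let $\zeta_i$ be the generic point of $f(E_i)$. The generic fiber of $E_i\ra f(E_i)$ is an exceptional curve over the two-dimensional normal local ring $\O_{Y,\zeta_i}$. The intersection matrices of such curves are negative definite (\cite{Lipman}, Lemma 14.1). So there are a divisor $G=\sum g_iE_i$ with positive integer coefficients and a rational number $\kappa>0$ such that $\O_X(-G)$ has degree $\kappa\lambda_i$ on the generic fiber of each $E_i$.

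Then $-G$ is $f$-ample over $Y^\circ=Y-S$, for some finite set $S\subset Z$ of closed points. We enlarge $S$ so that it contains the singular points of $Z$ and the points $f(E_j)$ for $j>r$. Over $Y^\circ$, the fibers of $f$ have dimension at most one, and $E$ is the support of $G$.

The first assertion of the next result goes back to a remark in \cite{MS}, Section 3.

\begin{proposition}
\label{strata}
There is a nonempty reduced closed curve $B\subset Y$, disjoint from $S$ and meeting $Z$ in a finite set, such that $Y-B$ is two-step affine. Every connected closed curve $C\subset Y$ containing $B$ satisfies \textup{(P3)}.
\end{proposition}

\begin{proof}
Let $U_0\subset Y$ be a nonempty affine open subset. Its reduced complement $F$ is a proper surface, whose normalization is projective (\cite{Artin}, Corollary 2.11). The property that every finite set of points lies in an affine open subset descends along finite surjections (\cite{Kollar}, Corollary 48). So there is a dense affine open subset $F_0\subset F$ that contains $S\cap F$ and all generic points of $Z$ lying on $F$. Put $B=F-F_0$. Then $W=Y-B$ is the disjoint union of $U_0$ and $F_0$.

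A quasicoherent sheaf supported on an affine closed subscheme has no higher cohomology, being a union of sheaves on affine thickenings. Let $\shF$ be quasicoherent on $W$. The local cohomology sheaves $\shH^q_{F_0}(\shF)$ vanish for $q\geq2$, because $U_0\ra W$ is affine. It follows that $H^q(W,\shF)=0$ for $q\geq2$.

Since $C$ is connected, we obtain $Y-C$ from $W$ by successively removing closed \emph{affine} curves $A\subset W'$. By the Hartshorne--Lichtenbaum Theorem (\cite{Hartshorne}, Theorem 3.1), we have $\shH^q_A(\shF)=0$ for $q\geq3$. The theorem applies because the completed local rings of $Y$ are domains. Hence $H^q_A(W',\shF)=0$ for $q\geq3$, and $H^q(W',\shF)\ra H^q(W'-A,\shF)$ is surjective for $q\geq2$. This gives (P3).
\end{proof}

Let $B'\subset X$ be the strict transform of $B$. We replace $G$ and $\kappa$ by a large multiple, so that over $Y^\circ$ the sheaf $\O_X(-G)$ is relatively very ample, the sheaf $\shI_{B'}(-G)$ is relatively generated, and
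\begin{equation}
\label{R1}
R^1f_*\O_X(-lG)|_{Y^\circ}=0\quad\text{for all } l\geq1.
\end{equation}
From now on $G$ is fixed. We regard $2G$ as a closed subscheme of $X$.

\begin{proposition}
\label{gamma}
There is a closed subscheme $\Gamma\subset 2G$ without embedded points, whose irreducible components are curves $\Gamma_1,\ldots,\Gamma_r$, taken with reduced structure, such that the following hold:
\begin{enumerate}
\item[(i)] Locally over $Y^\circ$, the scheme $\Gamma$ is the zero scheme of a section $\xi$ of $\O_{2G}(-G)$. It contains the scheme $B'\cap2G$.
\item[(ii)] The curve $\Gamma_i$ lies on $E_i$ and on no other $E_j$, and it has degree $\kappa\lambda_i$ over $f(E_i)$. At its generic point the ideal of $\Gamma$ is $(x,e^{2g_i})$, where $x,e$ are regular parameters on $X$ and $e$ defines $E_i$.
\item[(iii)] We have $H\cdot\Gamma_i>2g_i\lambda_i/b_i$.
\end{enumerate}
\end{proposition}

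\begin{proof}
The schematic image of $2G$ in $Y$ is a proper curve, so it has a very ample sheaf $\shA$. Let $\shF\subset\O_{2G}(-G)$ be the image of $\shI_{B'}(-G)$. Choose $a_0$ such that $f_*\shF\otimes\shA^{a_0}$ is globally generated. For $a>a_0$ consider the linear system
$$
H^0(2G,\shF\otimes f^*\shA^{a})\subset H^0(2G,\O_{2G}(-G)\otimes f^*\shA^{a}).
$$
Over $Y^\circ$ its base locus is the finite set $B'\cap E$, and over $Y^\circ-B$ it defines an embedding. Let $\xi$ be a general member, and let $\Gamma$ be the schematic closure of the part of its zero scheme that lies over $Y^\circ$. This has no embedded points, since $2G$ is Cohen--Macaulay, and (i) holds.

The section $\xi$ does not vanish on any curve in the fibers over $B\cap Z$. Nor does it vanish on a curve that lies on two components of $E$ and meets $f^{-1}(Y^\circ)$. By Bertini's Theorem, it cuts out an integral curve on the part of $E_i$ over $Y^\circ-B$. Its closure is $\Gamma_i$. The degree of $\Gamma_i$ over $f(E_i)$ is the degree of $-G$ on the generic fiber of $E_i$. This proves (ii).

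The divisor of $\xi$ on $E_i$ is a cycle $\Gamma_i+\Phi_i$, where $\Phi_i$ is supported on the finitely many curves of $E_i$ over $S$. The $H$-degree of this cycle tends to infinity with $a$. Fix a member $\xi_0$ of the system for $a_0$ that is nonzero on each $E_i$. Multiplying it by a section of $\shA^{a-a_0}$ without zeros on $S$, we get a member of the system for $a$ with the same multiplicities over $S$. By semicontinuity, these bound the multiplicities of $\Phi_i$. So $H\cdot\Phi_i$ stays bounded, and (iii) holds for $a\gg0$.
\end{proof}

We fix $\Gamma$, and let $T\subset X$ be the curve with ideal $\shI_T=\shI_\Gamma\cap\shI_{B'}$. Intersection numbers on normal surfaces are taken in the sense of Mumford.

\begin{proposition}
\label{surface}
For $m\gg0$, a general surface $D\in|mH|$ containing $T$ is integral and normal, and has the following properties:
\begin{enumerate}
\item[(i)] We have $E_j|_D=\Gamma_j+R_j$ for $j\leq r$ and $E_j|_D=R_j$ for $j>r$, where the $R_j$ are distinct integral curves not contained in $T$.
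\item[(ii)] Put $R=\bigcup R_j$. Over $Y^\circ$ and outside $R$, the schemes $D\cap2G$ and $\Gamma$ coincide. The finite set $\Gamma\cap f^{-1}(B)$ is disjoint from $R$.
\item[(iii)] On $D$ we have $2g_i\Gamma_i^2\leq -m\,H\cdot\Gamma_i+c$, with $c$ independent of $m$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $m\gg0$, the global sections of $\shI_T(mH)$ generate this sheaf and embed $X-T$. So $D$ is smooth outside $T$, and the curves $(D\cap E_j)-T$ are integral and distinct. By Proposition \ref{gamma}(ii), and because $B'$ is reduced, $D$ is smooth at the generic points of $T$ and generically transversal to $E_i$ along $\Gamma_i$. Thus $D$ is normal. It is connected, being ample. This gives (i).

Consider a point of $\Gamma$ over $Y^\circ$. Since $\Gamma$ contains $B'\cap2G$, its local equation $\xi$ on $2G$ lifts to an element of $\shI_T$. So $\xi$ generates $\shI_T\O_{2G}$, and the equation of $D$ on $2G$ has the form $\xi\eta$. By (i), the zero set of $\eta$ is $R$. For general $D$, the function $\eta$ is a unit at finitely many given points. This proves (ii).

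For (iii), let $\nu:\tilde\Gamma_i\ra\Gamma_i\subset X$ be the normalization, and let $\shE$ be the quotient of $\nu^*\shI_T$ by its torsion. This is a vector bundle of rank two that does not depend on $m$. The sections of $\shI_T(mH)$ generate $\shE(mH)$. As the rank exceeds the dimension of the curve, the equation of a general $D$ defines a subbundle $\nu^*\O_X(-mH)\subset\shE$.

Choose a resolution $\rho:\tilde D\ra D$ such that $\shI_T\O_{\tilde D}=\O_{\tilde D}(-\tilde T)$ is invertible and the strict transform of $\Gamma_i$ is $\tilde\Gamma_i$. The surjection $\shE\ra\O_{\tilde\Gamma_i}(-\tilde T)$ annihilates our subbundle. Therefore
$$
-\tilde T\cdot\tilde\Gamma_i=\deg\shE+m\,H\cdot\Gamma_i.
$$
The image of $\tilde T$ on $D$ is the Weil divisor $[T]=B'+\sum_{j\leq r}2g_j\Gamma_j$. Since $-\tilde T$ is $\rho$-nef, the exceptional divisor $\tilde T-\rho^*[T]$ is effective. Hence $\tilde T\cdot\tilde\Gamma_i\geq[T]\cdot\Gamma_i\geq2g_i\Gamma_i^2$, and (iii) follows.
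\end{proof}

Next we contract the residual curve, by a divisor whose degrees on the $\Gamma_i$ are proportional to the degrees of these curves over $Z$.

\begin{proposition}
\label{contraction}
For $m\gg0$ there is a birational morphism $g:D\ra\bar D$ onto a normal projective surface that contracts precisely the curves $R_j$. Moreover, there is an ample $\QQ$-Cartier divisor $\bar\Lambda$ on $\bar D$ with $\bar\Lambda\cdot g(\Gamma_i)=m\lambda_i$ for all $i$.
\end{proposition}

\begin{proof}
The exceptional divisors $E_j$ are numerically independent by the negativity lemma. The pairing $L\cdot L'\cdot H$ on numerical divisor classes of $X$ is nondegenerate by the Hodge Index Theorem. So there are $\QQ$-divisors $L_1,\ldots,L_n$ with $L_l\cdot E_j\cdot H=\delta_{lj}$.

Put $c_i=-\Gamma_i^2/m$. Propositions \ref{gamma}(iii) and \ref{surface}(iii) give
\begin{equation}
\label{negative}
\liminf_{m\ra\infty}c_i>\lambda_i/b_i>0.
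\end{equation}
For $u\in\QQ^r$ and $v\in\QQ^n$, consider the $\QQ$-divisor
\begin{equation}
\label{ansatz}
\Lambda=\Big(H+\sum v_jL_j\Big)\Big|_D+\Big(\sum b_jE_j|_D-\sum\frac{u_i}{c_i}\Gamma_i\Big).
\end{equation}
The intersection numbers of $\Gamma_i$ with fixed divisors on $X$ do not depend on $m$. For distinct $i,j\leq r$ we have $0\leq\Gamma_i\cdot\Gamma_j\leq E_i\cdot\Gamma_j$, by Proposition \ref{surface}(i). Consequently
$$
\tfrac1m\,\Lambda\cdot E_j|_D=\lambda_j+v_j+O(1/m),\qquad
\tfrac1m\,\Lambda\cdot\Gamma_i=u_i+O(1/m).
$$
Here each error term is an affine-linear function of $(u,v)$ whose coefficients are rational and of size $O(1/m)$. So for $m\gg0$ the $n+r$ equations
$$
\Lambda\cdot E_j|_D=m\lambda_j,\qquad\Lambda\cdot\Gamma_i=m\lambda_i
$$
have a unique rational solution, and it satisfies $u_i\ra\lambda_i$ and $v_j\ra0$ as $m\ra\infty$. The equations imply $\Lambda\cdot R_j=0$ for all $j$.

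For $m\gg0$ the first summand in (\ref{ansatz}) is ample. The second is supported on $E\cap D$, and it is effective by (\ref{negative}). So $\Lambda$ is big, and has positive degree on every curve not contained in $E$. Thus it is nef, and the $R_j$ are the only curves of degree zero.

Over $\overline{\FF}_p$, a nef and big invertible sheaf on a projective surface is semiample (\cite{Artin}; \cite{Keel}, Corollary 0.3). We apply this to a multiple of the pullback of $\Lambda$ to a resolution of $D$. The resulting contraction factors over $D$, and gives $g$ and $\bar\Lambda$.
\end{proof}

We now fix $m$ and $D$. Choose a finite set $\Omega\subset Z-S$ of closed points that contains $B\cap Z$, avoids the finite set $f(\Gamma\cap R)$, and has the same number $d\geq1$ of points on each one-dimensional component of $Z$. This is possible by Proposition \ref{surface}(ii). For each $z\in\Omega$, choose $t_z\in\O_{Y,z}$ inducing a uniformizer on $Z$.

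\begin{proposition}
\label{divisor}
There is a connected effective Cartier divisor $C'\subset D$ containing $B'$ such that $\O_D(C')$ has positive degree on each component of $C'$, and $C'\cap E$ is a finite set lying over $\Omega$. There is an integer $l\geq1$ such that, near each fiber $f^{-1}(z)$ with $z\in\Omega$, the subscheme $C'\cap2G\subset2G$ is defined by $t_z^l$ and $\xi$.
\end{proposition}

\begin{proof}
The functions $t_z$ define an effective Cartier divisor $\Delta$ on the scheme $\Gamma$, with support $\Gamma\cap f^{-1}(\Omega)$. It has degree $d\kappa\lambda_i$ on $\Gamma_i$. Let $\bar\Gamma\subset\bar D$ be the schematic image of $\Gamma\cup R$. As $g$ is an isomorphism near $\Delta$, we may regard $\Delta$ as a Cartier divisor on $\bar\Gamma$.

The degrees of $\Delta$ and $\bar\Lambda$ on the components of $\bar\Gamma$ are proportional. Over $\overline{\FF}_p$, a numerically trivial invertible sheaf on a proper scheme of dimension at most one has finite order. So some Cartier multiple of $\bar\Lambda$ has a section $\sigma$ on $\bar\Gamma$ whose divisor is a positive multiple of $\Delta$. In particular, $\sigma$ has no zeros on $g(R)$.

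The set $B'\cap E$ lies in the support of $\Delta$, hence so does $g(B')\cap\bar\Gamma$. A power of $\sigma$ therefore vanishes on the scheme $g(B')\cap\bar\Gamma$, and glues with the zero section on $g(B')$. By Serre vanishing, a further power extends to $\bar D$. Let $C'\subset D$ be the preimage of its zero scheme. It is disjoint from $R$ and maps isomorphically onto an ample divisor on $\bar D$, so it is connected. We have $C'\cap\Gamma=l\Delta$ for some $l\geq1$. Now the assertions follow from Proposition \ref{surface}(ii).
\end{proof}

We have no control over the exponent $l$. The following argument does not depend on it.

\begin{proof}[Proof of Theorem \ref{curves}]
We shall put a scheme structure on the curve $C=f(C')$. Fix $z\in\Omega$, and work on $X_z=X\times_Y\Spec\O_{Y,z}$. Coherent sheaves on $X_z$ have no $H^2$, and $H^0(X_z,\O)=\O_{Y,z}$. Let $\shJ$ be the ideal of $C'$ on $X_z$. Since $C'$ is Cohen--Macaulay and has no component in $E$, the sheaf $\bar\shJ=\shJ/\shJ(-2G)$ is the ideal of $C'\cap2G$ in $2G$. So we have a surjection
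$$
(t_z^l,\xi):\O_{2G}\oplus\O_{2G}(G)\lra\bar\shJ.
$$
By (\ref{R1}) it follows that $H^1(X_z,\bar\shJ(-qG))=0$ for $q\geq2$. Hence the maps
$$
H^1(X_z,\shJ(-(q+2)G))\lra H^1(X_z,\shJ(-qG))
$$
are surjective for $q\geq2$. By Serre vanishing and descending induction, all these groups are zero.

The cases $q=2$ and $q=3$ show that $t_z^l$ lifts to a section $t$ of $\shJ$, and that $\xi$ lifts to a section $x$ of $\shJ(-G)$. The map $(t,x):\O\oplus\O(G)\ra\shJ$ is surjective along the closed fiber by Nakayama's Lemma. So it is surjective on all of $X_z$.

Now regard $t$ and $x$ as elements of $\O_{Y,z}$. Outside $Z$ they generate the ideal of $C'$. On $Z$, the function $t$ agrees with $t_z^l$, so it vanishes only at $z$. Thus the ideal $(t,x)\subset\O_{Y,z}$ has height two. Since $\O_{Y,z}$ satisfies Serre's condition $(S_2)$, the sequence $t,x$ is regular. These ideals, for $z\in\Omega$, together with the ideal of $C'$ on $X-E=Y-Z$, define a closed subscheme $C\subset Y$ with support $f(C')$ that satisfies (P1).

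By construction, $f$ induces a finite morphism $h:C'\ra C$, and a map of normal bundles $\shN_{C'/X}\ra h^*\shN_{C/Y}$. Both are isomorphisms outside a finite set. The bundle $\shN_{C'/X}$ is an extension of $\O_X(D)|_{C'}$ by $\O_D(C')|_{C'}$, and these have positive degree on every component. On the normalization of a component, saturate the image of $\O_D(C')$ in the pullback of $\shN_{C/Y}$. The resulting subbundle and quotient both receive nonzero maps from invertible sheaves of positive degree. This proves (P2).

Finally, $C$ is connected and contains $B$. By Proposition \ref{strata} it satisfies (P3), and its complement lies in the two-step affine scheme $Y-B$.
\end{proof}

\section{Existence of global resolutions}

We come to the main result.

\begin{theorem}
\label{main}
Let $k$ be an algebraic extension of a finite field, and let $Y$ be a separated normal $k$-scheme of finite type with $\dim Y\leq3$. Then every coherent $\O_Y$-module is a quotient of a vector bundle.
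\end{theorem}

It remains to find the bundle required by Theorem \ref{criterion}. The following construction is that of Mathur and Schr\"oer (\cite{MS}, Sections 3--5). We repeat it because we need the class of the bundle.

\begin{proposition}
\label{gluing}
Let $W$ be a two-step affine scheme. Then every coherent $\O_W$-module $\shM$ is a quotient of a vector bundle whose class in $K_0(W)$ is a multiple of $[\O_W]$.
\end{proposition}

\begin{proof}
Let $\Spec A_1\subset W$ be an affine open subset with affine complement $F$. Let $A_2$ be the inverse limit of the coordinate rings of the infinitesimal neighborhoods of $F$. There is a flat morphism $\Spec A_2\ra W$ that is an isomorphism over each of these neighborhoods (\cite{MS}, Section 3). As $W$ is separated, the fiber product of $\Spec A_1$ and $\Spec A_2$ over $W$ is an affine scheme $\Spec A_{12}$. By flat gluing \cite{MB}, quasicoherent sheaves on $W$ are equivalent to pairs of modules over $A_1$ and $A_2$ with an isomorphism over $A_{12}$.

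Let $M_1,M_2$ be the modules given by $\shM$. Choose surjections $u:A_1^a\ra M_1$ and $v:A_2^b\ra M_2$. Over $A_{12}$ they have the same target, so there are matrices $\alpha,\beta$ with $u\alpha=v$ and $v\beta=u$. The matrix
$$
\theta=\begin{pmatrix}1&0\\ \beta&1\end{pmatrix}\begin{pmatrix}1&-\alpha\\0&1\end{pmatrix}\in\GL_{a+b}(A_{12})
$$
satisfies $(0,v)\theta=(u,0)$. Gluing two free modules of rank $a+b$ by $\theta$, we get a vector bundle $\shV$ with a surjection onto $\shM$.

Excision and localization (\cite{TT}, Theorems 7.1 and 7.4) give a Mayer--Vietoris sequence for our square. Its boundary homomorphism $K_1(A_{12})\ra K_0(W)$ sends $[\theta]$ to $[\shV]-(a+b)[\O_W]$, up to sign. But $\theta$ is a product of elementary matrices, so $[\theta]=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\shM$ be a coherent $\O_Y$-module. As in \cite{SV}, we first enlarge the ground field. Since $k$ is perfect, $Y\otimes\bar k$ is normal. A surjection from a vector bundle onto $\shM\otimes\bar k$ is defined over a finite extension $k'$ of $k$. Its direct image on $Y$ is a surjection from a vector bundle onto $\shM\otimes k'$, which is a sum of copies of $\shM$. So we may assume $k=\overline{\FF}_p$.

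We may also assume that $Y$ is integral. The resolution property passes to closed subschemes, so after taking the product with an affine space we have $\dim Y=3$. Finally, we replace $Y$ by the normalization of an integral Nagata compactification, and $\shM$ by a coherent extension.

Theorem \ref{curves} now gives a positive curve $C\subset Y$ whose complement $U$ lies in a two-step affine open subset. By Proposition \ref{gluing}, the sheaf $\shM|_U$ is a quotient of a vector bundle whose class is a multiple of $[\O_U]$. This class extends to $Y$, and Theorem \ref{criterion} applies.
\end{proof}

\section{Applications to K-groups}

Let $Y$ be as in Theorem \ref{main}. On a separated noetherian scheme with the resolution property, vector bundles compute the $K$-theory of perfect complexes (\cite{SV}, Section 3; \cite{Totaro}, Section 2). So the comparison that Schr\"oer and Vezzosi proved for normal surfaces holds for $Y$.

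\begin{corollary}
Every perfect complex on $Y$ is quasiisomorphic to a bounded complex of vector bundles. The natural map from the Quillen $K$-theory spectrum of vector bundles on $Y$ to the Waldhausen $K$-theory spectrum of perfect complexes is a homotopy equivalence.
\end{corollary}

By \cite{Totaro}, Theorem 1.1, the scheme $Y$ is also the quotient of a quasiaffine scheme by a free action of some $\GL_n$. Furthermore, we obtain nontrivial vector bundles.

\begin{corollary}
Every integral normal proper threefold $Y$ over an algebraic extension of a finite field carries a vector bundle $\shV$ with $\chi(\shV)\neq\operatorname{rank}(\shV)\chi(\O_Y)$.
\end{corollary}

\begin{proof}
The residue field of a regular closed point has a finite resolution by vector bundles. The alternating sum of their ranks is zero, whereas that of their Euler characteristics is positive.
\end{proof}

\section{Counterexamples}

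The purpose of this section is to delimit Theorem \ref{main}. Both examples contain the same smooth proper threefold $W$, whose construction is in the spirit of Hironaka's nonprojective threefolds and of the surfaces in \cite{Schroeer}. We start over an algebraically closed field.

Let $\ell_1,\ell_2$ be the two rulings of $\Sigma=\PP^1\times\PP^1$. Let $A_1,A_2$ be the line bundles with $A_i\cdot\ell_i=1$ and $A_i\cdot\ell_j=5$ for $i\neq j$. Choose a section $s$ of $A_1\otimes A_2$ with smooth zero locus. In the bundle of lines in $A_1\oplus A_2\oplus\O_\Sigma$, the equation $x_1x_2=sz^2$ defines a smooth threefold $X_0$, which is a conic bundle over $\Sigma$. It has disjoint sections $E_1=\{z=x_2=0\}$ and $E_2=\{z=x_1=0\}$, with normal bundles $A_1^\vee$ and $A_2^\vee$. Its Picard group is generated by $\Pic(\Sigma)$, $E_1$ and $E_2$. Write $\gamma_i\subset E_i$ for a curve lying over a line of the ruling $\ell_i$.

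The map $(x_1:z)$ exhibits $X_0$ as the blowing-up of a $\PP^1$-bundle along a curve disjoint from $E_1$. That $\PP^1$-bundle is the blowing-up of a $\PP^2$-bundle over $\PP^1$ along a section, with exceptional divisor $E_1$. So we can contract the curves $\gamma_1$ and obtain a smooth projective threefold. The same holds for the curves $\gamma_2$. Performing both contractions, by gluing, we get a smooth proper threefold $W_0$ in which $E_i$ becomes a smooth curve $Z_i$. The blowing-up of $W_0$ along either $Z_i$ is projective.

Let $X\ra W$ be obtained from $X_0\ra W_0$ by blowing up one point outside $E_1\cup E_2$, with exceptional plane $F$. Let $\varphi$ be a general fiber of $\pi:X\ra\Sigma$, and let $T\subset X$ be the preimage of a general curve of class $\ell_1+\ell_2$. This smooth surface is a nef divisor on $X$. It embeds into $W$, because it meets each $\gamma_i$ transversally in one point.

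The classes $\pi^*\beta+m_1E_1+m_2E_2$ with $\beta\in\Pic(\Sigma)$ and $m_i=\beta\cdot\ell_i$ make up $\Pic(W_0)$. Their degrees on $Z_1$, $Z_2$ and $\varphi$ are
\begin{equation}
\label{degrees}
m_2-5m_1,\qquad m_1-5m_2,\qquad m_1+m_2.
\end{equation}
Fix an invertible $\O_W$-module $\shL$ with negative degree on $\varphi$.

\begin{proposition}
\label{inequality}
A vector bundle $\shV$ on $W$ with $\ch_2(\shV)\cdot T=0$ is trivial on the generic fiber of $\pi$. In particular, it does not surject onto $\shL$.
\end{proposition}

\begin{proof}
The $\QQ$-divisor $h=\frac12(E_1+E_2)|_T+2\varphi$ on $T$ has $h^2=h\cdot\varphi=1$. As a curve class on $X$ it is numerically equivalent to $\gamma_1+\gamma_2$. Indeed, both classes have degree $-1$ on $E_1$ and $E_2$, degree zero on $F$, and image $\ell_1+\ell_2$ in $\Sigma$.

On the generic fiber of $\pi$, the bundle $\shV$ splits into invertible sheaves of degrees $a_1\geq\ldots\geq a_n$. The partial sums extend to a flag of saturated subsheaves of $\shV_X$. Its graded pieces are torsion free of rank one. Let $\mu_j$ be their first Chern classes, and put $e_j=\mu_j\cdot h$. Along a general curve $\gamma_i$, the flag is generically a flag of subbundles, and $\shV_X$ is trivial. So $e_1+\ldots+e_j\leq0$ for all $j$, with equality for $j=n$. Summation by parts gives $\sum a_je_j\leq0$.

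Each graded piece is an invertible sheaf times the ideal of a subscheme of codimension at least two. As $T$ is nef, we get $2\ch_2(\shV)\cdot T\leq\sum\mu_j^2\cdot T$. On $T$, the orthogonal complement of $h$ and $\varphi$ is negative definite, whence $\mu_j^2\cdot T\leq2a_je_j-a_j^2$. Altogether $0\leq-\sum a_j^2$, so all $a_j$ vanish.
\end{proof}

It remains to embed $W$ into schemes on which all vector bundles satisfy this numerical condition.

\begin{proposition}
\label{nonnormal}
Over $\overline{\FF}_p$ there is a reduced separated threefold without the resolution property.
\end{proposition}

\begin{proof}
The surface $T$ is defined over a finite field, so it has a Frobenius endomorphism $\Phi$ of degree $q^2>1$. Pinch $T\times\Aff^1$ by identifying $(y,0)$ with $(\Phi(y),1)$. Then attach $W$ by identifying $T\subset W$ with a third fiber. By \cite{Ferrand}, these pushouts exist, and the result $Y$ is reduced, separated and of finite type.

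For a vector bundle $\shV$ on $Y$, the degree of $\ch_2(\shV)$ on $T\times\{t\}$ does not depend on $t$. Its value at $t=0$ is $q^2$ times its value at $t=1$, so it vanishes. By Proposition \ref{inequality}, the $\O_Y$-module $\shL$ is not a quotient of $\shV$.
\end{proof}

\begin{proposition}
\label{fourfold}
Over every field and for every $n\geq4$, there is a separated normal scheme of finite type and dimension $n$ without the resolution property.
\end{proposition}

\begin{proof}
Taking products with affine spaces, we reduce to $n=4$. An example over the algebraic closure descends to a finite extension, and may then be regarded as a scheme over the given field. So we assume that the field is algebraically closed.

Fix $i\in\{1,2\}$. Choose an ample divisor $A$ on the blowing-up of $W_0$ along $Z_i$ such that $A-F$ and $A-2F$ are very ample on the blowing-up of $W$ along $Z_i$. For $j=1,2$, take a general pencil in $|A-jF|$. Its base curve is irreducible. Let $B_{ij}\subset W$ be the image of this curve, and put $U_{ij}=W-(Z_i\cup B_{ij})$. The pencil defines a dominant morphism $w:U_{ij}\ra\PP^1$. It is affine, because the preimage of a standard chart is obtained from the complement of an ample divisor by removing the Cartier divisor $E_i$.

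Suppose that a class $\alpha\in\operatorname{CH}_1(W)_\QQ$ vanishes on all four $U_{ij}$. We claim that $\alpha\cdot T=0$. For fixed $i$, write $\alpha=x_j[Z_i]+y_j[B_{ij}]$. Intersecting with $F$ gives $y_1=4y_2$. If $L\in\Pic(W_0)$ has degree zero on $Z_i$, then $\alpha\cdot L=y_j\,A^2\cdot L$ for both $j$, and therefore $\alpha\cdot L=0$. By (\ref{degrees}), such classes $L$, for $i=1,2$, span $\Pic(W_0)_\QQ$. This space contains the class of $T$, which proves the claim.

For $U=U_{ij}$, choose a coherent subsheaf $\shB\subset w_*\O_U$ that contains $1$ and generates this algebra. Let $K$ be the normalization of the relative spectrum of the Rees algebra $\bigoplus_{l\geq0}\shB^l\tau^l\subset(w_*\O_U)[\tau]$ over $\PP^1$. It is separated and normal, and $\tau$ maps it to $\Aff^1$. The natural morphism $U\times\Aff^1\ra K$ is an isomorphism where $\tau\neq0$, and maps $U\times\{0\}$ into a curve.

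Choose four distinct points $t_{ij}\in\Aff^1$, with complement $V$. Put $\tau=t-t_{ij}$ in the preceding construction, and let $K_{ij}$ be the part of $K$ over $V\cup\{t_{ij}\}$. Glue each $K_{ij}$ to $W\times V$ along $U_{ij}\times V$. The result is a normal fourfold $Y$. It is separated, because it is separated over each of the open sets $V\cup\{t_{ij}\}$ of $\Aff^1$. We identify $W$ with the fiber over a point $t_0\in V$.

Let $\shV$ be a vector bundle on $Y$, and pull it back to $U_{ij}\times(V\cup\{t_{ij}\})$. By localization and homotopy invariance for Chow groups, $\ch_2$ has the same restriction to the fibers over $t_0$ and $t_{ij}$. On the latter the bundle is a pullback from a curve, so this restriction is zero. Thus $\ch_2(\shV|_W)$ vanishes on every $U_{ij}$. By the claim and Proposition \ref{inequality}, the $\O_Y$-module $\shL$ is not a quotient of $\shV$.
\end{proof}

\end{document}
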